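\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,esint,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\EL}{\mathcal{E}_{\rm L}}
\newcommand{\CL}{\mathcal{C}_{\rm L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dH}{\,\mathrm{d}\mathcal{H}^{n-1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[A calibration for the map $x/|x|$]{A calibration for the map $x/|x|$ and the fractional Dirichlet energy}
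\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $x/|x|$ is the unique minimizer of the fractional Dirichlet energy among maps from $\R^n$ to $\Sph^{n-1}$ with the same exterior values, for every $n\geq2$, every $s\in(0,1)$, and every bounded open set. This is the nonlocal counterpart of the theorem of Brezis, Coron, and Lieb and of Lin. In low dimensions it was known only for $n=2$ and $s=1/2$.

The proof constructs a calibration, in the sense of Cabr\'e, Erneta, and Felipe-Navarro. The translates of $x/|x|$ do not form a field of extremals, but their images under each resolvent of the Laplacian do. The method covers cylindrical vortices and a large class of kernels. As an application, we obtain minimizing vortices for a fractional Ginzburg-Landau energy.
\end{abstract}

\maketitle

\section{Introduction}

A map from a ball of $\R^n$ into the sphere $\Sph^{n-1}$ cannot be continuous if its boundary values have nonzero degree. The simplest singularity that it may have is that of $x/|x|$. This map is known to minimize the Dirichlet energy when $n\geq 3$, and it is the basic example in the regularity theory of harmonic maps.

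In this article we establish the same property for the fractional Dirichlet energy
\begin{equation}\label{Es}
\E_s(u):=\frac12\iint_{Q(\Omega)}\frac{|u(x)-u(y)|^2}{|x-y|^{d+2s}}\dd x\dd y .
\end{equation}
Here $s\in(0,1)$, $\Omega\subset\R^d$ is a bounded open set, $\Omega^c=\R^d\setminus\Omega$, and
\[
Q(\Omega):=(\R^d\times\R^d)\setminus(\Omega^c\times\Omega^c).
\]
Given $2\leq n\leq d$, we write $x=(x',x'')\in\R^n\times\R^{d-n}$ and set
\[
u_*(x):=\frac{x'}{|x'|},\qquad
\A:=\big\{u\colon\R^d\to\Sph^{n-1}\text{ measurable}\ :\ u=u_*\text{ a.e. in }\Omega^c\big\}.
\]
Our main result, Theorem~\ref{thm:main}, states that $u_*$ is the only minimizer of $\E_s$ in $\A$, with no restriction on $n$, $d$, $s$, or $\Omega$. The main case is $d=n$, where $u_*=x/|x|$.

Critical points of \eqref{Es} with values in a sphere are called \emph{$s$-harmonic maps}. Their study began with Da Lio and Rivi\`ere~\cite{DLR}. The singular set of a minimizer has Hausdorff dimension at most $d-2$; see Millot and Sire~\cite{MS} and Millot, Pegon, and Schikorra~\cite{MPS}, as well as~\cite{HXZ} for recent developments. Taking $n=2$, our theorem shows that this bound is attained for every $s\in(0,1)$. Homogeneous minimizers with values in $\Sph^1$ also appear in the theory of fractional mass in codimension two~\cite{CFP}.

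\subsection{Calibrations and fields of extremals}

We will use the following relaxed notion of calibration, taken from \cite[Definition~1.1]{CEF}.

\begin{definition}\label{def:cal}
Let $\E$ be a functional on a class $\A$ of maps with a common Dirichlet datum, and let $u_*\in\A$. A functional $\C$ on $\A$ is a \emph{calibration} for $\E$ and $u_*$ if
\begin{enumerate}[label=($\mathcal C$\arabic*)]
\item\label{C1} $\C(u_*)=\E(u_*)$;
\item\label{C2} $\C(u)\leq\E(u)$ for every $u\in\A$;
\item\label{C3} $\C(u_*)\leq\C(u)$ for every $u\in\A$.
\end{enumerate}
\end{definition}

These three conditions give $\E(u_*)\leq\E(u)$ for all $u\in\A$. In the theory of Weierstrass, a calibration is produced by a \emph{field of extremals}, that is, a family of critical points whose graphs (the \emph{leaves}) form a foliation. The difference $\E-\C$ is the integral of an \emph{excess} which vanishes on the leaves.

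The first nonlocal calibrations were found by Cabr\'e~\cite{Cabre} and Pagliari~\cite{Pagliari}, for nonlocal perimeters. Cabr\'e, Erneta, and Felipe-Navarro~\cite{CEF} then developed a Weierstrass theory for scalar equations involving the fractional Laplacian. They work directly with the kernel, without the extension problem, and obtain the calibration by integrating the Euler-Lagrange and Neumann operators of the leaves across the foliation. In particular, a solution is a minimizer whenever its translates form a field. Nonlocal calibrations have recently been used to prove the minimality of the Simons cone for the fractional perimeter; see~\cite{dPW}, and also~\cite{NP}. All these results concern scalar functions or sets, and they depend on the order of the real line.

\subsection{The classical theory}

The minimality of $x/|x|$ for the Dirichlet energy was proved by J\"ager and Kaul~\cite{JK} for $n\geq7$, by Brezis, Coron, and Lieb~\cite{BCL} for $n=3$, and by Lin~\cite{Lin} for all $n\geq3$. Coron and Gulliver~\cite{CG} gave another proof, which also applies to cylindrical maps and to some $p$-energies.

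There is an essential difference between high and low dimensions. For $n\geq7$ the result follows from Hardy's inequality, and it remains true if $\Sph^{n-1}$ is regarded as the equator of a larger sphere. For $3\leq n\leq6$ this stronger statement is false~\cite{JK}. Thus, a proof has to detect the dimension of the target. Lin achieves this with a null-Lagrangian which agrees with $|\nabla u|^2$ on all the translates of $x/|x|$. We recall it in Section~\ref{sec:field}.

\subsection{The nonlocal problem}

Since $(-\Delta)^s u_*$ is a constant multiple of $|x'|^{-2s}u_*$, the argument of J\"ager and Kaul can be repeated with the fractional Hardy inequality~\cite{Herbst}. Again, this works only when $n$ is large (for $s=1/2$ it fails if $n\leq5$). Outside that range, the only case previously known to us is $n=2$, $s=1/2$. It is due to Millot and Pegon~\cite{MP}, who use the harmonic extension and conformal features which are particular to this case.

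The construction of \cite{CEF} cannot be applied here, for two reasons. First, its ellipticity condition fails. If $n=2$ and we write $u(x)=e^{i\alpha}$ and $u(y)=e^{i\beta}$, then the mixed derivative of $|u(x)-u(y)|^2$ with respect to $\alpha$ and $\beta$ is $-2\cos(\alpha-\beta)$, which changes sign. Second, the graphs of the translates of $u_*$ intersect each other.

We proceed by smoothing. Let $k$ be the fundamental solution of $1-\Delta$ in $\R^d$, and let $k_\eps:=\eps^{-d}k(\cdot/\eps)$ be the kernel of the resolvent $(1-\eps^2\Delta)^{-1}$. When $d=n$, the graphs of the translates of $k_\eps*u_*$ foliate the product of $\R^n$ and the open unit ball. Moreover, they are extremals of the local Lagrangian
\[
G_\eps(v):=\eps^2|\nabla v|^2+(1-|v|)^2 .
\]
We consider kernels of the form
\begin{equation}\label{K}
K=\int_0^\infty k_\eps\dd\mu(\eps),
\end{equation}
where $\mu$ is a nonzero, nonnegative, $\sigma$-finite Borel measure, together with the energies
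\[
\E_K(u):=\frac12\iint_{Q(\Omega)}|u(x)-u(y)|^2K(x-y)\dd x\dd y .
\]
By homogeneity, the choice $\mathrm d\mu=\eps^{-1-2s}\dd\eps$ gives a positive multiple of $|z|^{-d-2s}$.\footnote{The operators associated with \eqref{K} are the complete Bernstein functions of $-\Delta$ with no constant or linear term; see~\cite{SSV}. Another example is $(m^2-\Delta)^s-m^{2s}$.}
For $u\in\A$ we define
\begin{equation}\label{calib}
\begin{split}
\C_\eps(u)&:=\E_{k_\eps}(u_*)+\int_{\R^d}\big\{G_\eps(k_\eps*u)-G_\eps(k_\eps*u_*)\big\}\dd x,\\
\C_K(u)&:=\int_0^\infty\C_\eps(u)\dd\mu(\eps).
\end{split}
\end{equation}
The first integrand decays exponentially, and we will see that $\C_\eps\geq0$. We can now state our main result.

\begin{theorem}\label{thm:main}
Let $d\geq n\geq2$ and let $\Omega\subset\R^d$ be a bounded open set. Let $K$ be as in \eqref{K}, with $\E_K(u_*)<\infty$. Then the following hold.
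\begin{enumerate}[label={\rm(\alph*)}]
\item For every $u\in\A$ and $\eps>0$,
\[
\E_{k_\eps}(u)=\C_\eps(u)+2\int_{\R^d}\big(|k_\eps*u|-u\cdot(k_\eps*u)\big)\dd x .
\]
\item For every $u\in\A$ and $\eps>0$, we have $\C_\eps(u)\geq\C_\eps(u_*)$. Consequently, $\C_K$ is a calibration for $\E_K$ and $u_*$.
\item If $u\in\A$ is not equal to $u_*$ almost everywhere, then $\E_K(u)>\E_K(u_*)$.
\end{enumerate}
In particular, for every $s\in(0,1)$, the map $u_*$ is the unique minimizer of $\E_s$ in $\A$.
\end{theorem}

Part (a) is a nonlocal Weierstrass representation formula. Its excess is nonnegative and vanishes on all the translates of $u_*$. The decomposition of a fractional power into resolvents is classical. What makes it useful here is that the constraint $|u|=1$ becomes, at each scale $\eps$, a potential which does not depend on $x$.

Part (b) amounts to the minimality of the radial vortex for the Ginzburg-Landau energy with Lagrangian $G_\eps$. For the usual potential $(1-|v|^2)^2$, the minimality of the vortex comes from the work of Mironescu~\cite{Mir} and Sandier~\cite{San} for $n=2$, Millot and Pisante~\cite{MPi} for $n=3$, and Pisante~\cite{Pis} for $n\geq4$. Our potential is imposed on us by (a) and is not differentiable at the origin, so we give a complete proof, which follows the strategy of those papers. We compare a minimizer in a large ball with the leaf passing through one of its zeros, by means of a functional of the modulus which has the same form as the calibration of \cite[Theorem~3.1]{CEF}. The corresponding excess has no pointwise sign. We control it on spheres through Mironescu's device of dividing by the profile of the vortex, in the form used in \cite{MPi,Pis}. The dimension of the target enters in the existence of the zero and in its location.

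\subsection{An application to fractional vortices}

Let $d=n$ and let $c_{n,s}$ be the usual normalizing constant of $(-\Delta)^s$. For maps $v\colon\R^n\to\R^n$, consider the fractional Ginzburg-Landau energy
\[
\mathcal F_s(v):=c_{n,s}\,\E_s(v)+\int_\Omega(1-|v|)^2\dd x .
\]

\begin{corollary}\label{cor:GL}
Let $n\geq2$, $s\in(0,1)$, and $V:=(1+(-\Delta)^s)^{-1}u_*$. Then $V(x)=F(|x|)\,x/|x|$, where $F$ increases from $0$ to $1$. For every bounded open set $\Omega\subset\R^n$, the map $V$ is the unique minimizer of $\mathcal F_s$ among measurable maps that agree with $V$ in $\Omega^c$.
\end{corollary}

The proof uses Theorem~\ref{thm:main} for a kernel which is not homogeneous. It does not extend to the quartic potential considered in~\cite{MS}, and we leave that case open.

\subsection{Outline of the article}

In Section~\ref{sec:field} we introduce the field of extremals and recall the null-Lagrangian of Lin. Section~\ref{sec:local} establishes the minimality of the leaves for the local energy. In Section~\ref{sec:nonlocal} we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:GL}. Appendix~\ref{app} contains the elementary properties of the profile of the leaves.

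\section{The field of extremals and the null-Lagrangian of Lin}\label{sec:field}

In this section and the next one we take $d=n$ and $\eps=1$. We write $G=G_1$ and
\[
\EL(v;D):=\int_D G(v)\dd x=\int_D\big\{|\nabla v|^2+(1-|v|)^2\big\}\dd x
\]
for maps $v\colon D\subset\R^n\to\R^n$. The letter $C$ denotes constants depending only on $n$.

Recall that, in any dimension, $k$ is a positive and radially decreasing probability density, and that $k$ and $\nabla k$ are integrable and decay exponentially at infinity. Let
\[
U:=k*u_*,\qquad\text{so that}\qquad -\Delta U+U=u_* .
\]
The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:f}
We have $U\in C^1(\R^n;\R^n)$ and $U(x)=f(|x|)\,x/|x|$, where the function $f\in C^1([0,\infty))\cap C^\infty((0,\infty))$ satisfies $f(0)=0$, $f'(0)>0$, and
\begin{gather}
f''+\frac{n-1}{r}f'-\frac{n-1}{r^2}f=f-1,\label{ode}\\
0<f<1,\qquad 0<rf'\leq f\label{fineq}
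\end{gather}
for $r>0$. Moreover, as $r=|x|\to\infty$,
\begin{equation}\label{asymp}
1-f=\frac{n-1}{r^2}+O(r^{-3}),\qquad f'=O(r^{-3}),\qquad \nabla U=\nabla u_*+O(r^{-3}).
\end{equation}
\end{lemma}

Thus $U$ is a bijection of $\R^n$ onto $B_1$, and the graphs of the maps $U(\cdot-a)$, $a\in\R^n$, foliate $\R^n\times B_1$. Each of these maps solves the Euler-Lagrange equation of $\EL$, in the following sense.

\begin{definition}\label{def:sol}
Let $D\subset\R^n$ be open. A map $v\in C^1(D;\R^n)$ with $|v|\leq1$ is a \emph{solution} in $D$ if
\[
-\Delta v+v=\sigma\quad\text{in the sense of distributions in }D,
\]
for some measurable map $\sigma$ with $|\sigma|\leq1$ and $\sigma\cdot v=|v|$ almost everywhere.
\end{definition}

Note that $\sigma=v/|v|$ wherever $v\neq0$. Since $|\Delta v|\leq2$, solutions are locally uniformly bounded in $W^{2,p}$ for every $p<\infty$. In particular, there is $C_0=C_0(n)$ such that
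\begin{equation}\label{grad}
|\nabla v(x)|\leq C_0\qquad\text{whenever }B_1(x)\subset D.
\end{equation}
Moreover, every sequence of solutions has a subsequence converging in $C^1_{\rm loc}$. The limit is a solution, since the conditions on $\sigma$ are preserved under weak-$*$ limits.

We have $\nabla v=0$ a.e. in $\{v=0\}$, and hence $\partial_j(1-|v|)^2=2(v-\sigma)\cdot\partial_jv$ almost everywhere. It follows that the tensor $G(v)\delta_{ij}-2\,\partial_iv\cdot\partial_jv$ is divergence free. Testing it against $x-a$ gives the Pohozaev identity
\begin{equation}\label{poho}
r\int_{\partial B_r(a)}\big\{G(v)-2|\partial_\nu v|^2\big\}\dH=\int_{B_r(a)}\big\{(n-2)|\nabla v|^2+n(1-|v|)^2\big\}\dd x
\end{equation}
for balls compactly contained in $D$. As a consequence,
\begin{equation}\label{mono}
r\mapsto r^{2-n}\EL(v;B_r(a))\quad\text{is nondecreasing.}
\end{equation}

At large scales the leaves look like translates of $u_*$, and there we will use the theorem of Lin~\cite{Lin}. We include its proof because we also need the case of equality.

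\begin{proposition}\label{prop:lin}
Let $n\geq3$ and let $u\in H^1(B_1;\Sph^{n-1})$ satisfy $u=u_*$ on $\partial B_1$. Then $\int_{B_1}|\nabla u|^2\dd x\geq\int_{B_1}|\nabla u_*|^2\dd x$, with equality only if $u=u_*$.
\end{proposition}

\begin{proof}
Extend $u$ by $u_*$ outside $B_1$, and let $N(u):=(\dv u)^2-\tr\big((\nabla u)^2\big)$. By approximation,
\begin{equation}\label{null}
\dv\big(u\dv u-(u\cdot\nabla)u\big)=N(u)
\end{equation}
in the sense of distributions. Testing with a cut-off function equal to $1$ near $\overline{B_1}$, we see that $\int_{B_1}N(u)\dd x=\int_{B_1}N(u_*)\dd x$.

At almost every point, $\nabla u$ takes values in $u^\perp$. Let $T$ be its restriction to $u^\perp$, with symmetric part $T_1$ and antisymmetric part $T_2$. Then $|\nabla u|^2=|T|^2+|(u\cdot\nabla)u|^2$ and
\[
N(u)=(\tr T_1)^2-|T_1|^2+|T_2|^2\leq(n-2)|T_1|^2+|T_2|^2\leq(n-2)|T|^2 .
\]
Therefore
\[
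|\nabla u|^2-\frac{N(u)}{n-2}\geq|(u\cdot\nabla)u|^2 .
\]
The left-hand side vanishes for $u_*$, and the inequality of the statement follows.

If equality holds, then $(u\cdot\nabla)u=0$ and $N(u)=(n-2)|\nabla u|^2$ a.e. in $\R^n$. The function $q:=|x|^2-(x\cdot u)^2\geq0$ belongs to $H^1\cap L^\infty$ and vanishes outside $B_1$. We have $u\cdot\nabla(x\cdot u)=1$, and hence $u\cdot\nabla q=0$. Testing \eqref{null} with $q$ gives $\int q|\nabla u|^2\dd x=0$, so that $q\dv u=0$ almost everywhere. Thus
\[
0=\int_{\R^n}\dv\big(q\,(x\cdot u)\,u\big)\dd x=\int_{\R^n}q\dd x .
\]
We deduce that $u\cdot u_*=\pm1$ almost everywhere. Since $u\cdot u_*\in H^1_{\rm loc}(\R^n\setminus\{0\})$, it is constant, and hence $u=u_*$.
\end{proof}

\section{The minimality of the leaves for the local energy}\label{sec:local}

The goal of this section is the following result.

\begin{theorem}\label{thm:local}
Let $n\geq2$ and let $\zeta\in C^1(\R^n;\R^n)$ be such that $\zeta$ and $\nabla\zeta$ decay exponentially at infinity. Then
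\[
\int_{\R^n}\big\{G(U+\zeta)-G(U)\big\}\dd x\geq0 .
\]
\end{theorem}

We start by building a calibration for the modulus. For maps of the form $g(|x|)\,x/|x|$, the Lagrangian $G$ reduces to $|\nabla g|^2+(n-1)g^2/|x|^2+(1-g)^2$. Its Euler-Lagrange and Neumann operators are
\[
\mathcal L(g)=2\Big(-\Delta g+\frac{n-1}{|x|^2}\,g+g-1\Big)\qquad\text{and}\qquad\mathcal N(g)=2\,\partial_\nu g .
\]
By \eqref{ode} we have $\mathcal L(tf)=2(t-1)$. Hence $\{tf\}_{t\geq0}$ is a field in $\R^n\setminus\{0\}$, made of subsolutions below $f$ and of supersolutions above it. We integrate both operators across this field (compare \cite[Theorem~3.1]{CEF}) and set
\begin{align*}
\CL(v;B_\rho):={}&\EL(U;B_\rho)+\int_{B_\rho}\int_{f}^{|v|}\mathcal L(tf)\big|_{t=\lambda/f}\dd\lambda\dd x\\
&+\int_{\partial B_\rho}\int_f^{|v|}\mathcal N(tf)\big|_{t=\lambda/f}\dd\lambda\dH .
\end{align*}
From now on, given $v$, we write $w:=v/f(|x|)$. Computing the inner integrals,
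\begin{equation}\label{CL}
\CL(v;B_\rho)=\EL(U;B_\rho)+\int_{B_\rho}f\,(1-|w|)^2\dd x+\int_{\partial B_\rho}ff'\,(|w|^2-1)\dH .
\end{equation}

\begin{lemma}\label{lem:rep}
Let $v\in C^1(\overline{B_\rho};\R^n)$ with $v(0)=0$. Then
\begin{equation}\label{rep}
\EL(v;B_\rho)=\CL(v;B_\rho)+\int_{B_\rho}f^2\Big(|\nabla w|^2-\frac{n-1}{|x|^2}|w|^2\Big)\dd x .
\end{equation}
In addition,
\begin{equation}\label{EU}
\EL(U;B_\rho)=\int_{B_\rho}(1-f)\dd x+\int_{\partial B_\rho}ff'\dH .
\end{equation}
\end{lemma}

\begin{proof}
Away from the origin we have $|\nabla v|^2=f^2|\nabla w|^2+\dv(f|w|^2\nabla f)-f|w|^2\Delta f$. Using \eqref{ode} and $(1-|v|)^2=1-2f|w|+f^2|w|^2$, we obtain
\[
G(v)=f^2\Big(|\nabla w|^2-\frac{n-1}{|x|^2}|w|^2\Big)+f(1-|w|)^2+(1-f)+\dv\big(f|w|^2\nabla f\big).
\]
We integrate this identity in $B_\rho\setminus B_\delta$ and let $\delta\to0$. Since $w$ is bounded, the inner boundary term tends to zero. For $v=U$ the first two terms on the right vanish, which gives \eqref{EU}. The general case then gives \eqref{rep}.
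\end{proof}

The excess in \eqref{rep} may be negative. The next lemma gives a substitute for its positivity when $v$ is a solution which meets the leaf $U$ at the origin. In polar coordinates $x=r\theta$, define
\begin{equation}\label{H}
H_v(r):=\fint_{\Sph^{n-1}}\Big\{|\nabla_\theta w|^2-(n-1)|w|^2+\frac{r^2}{f}(1-|w|)^2-r^2|w_r|^2\Big\}\dd\theta .
\end{equation}

\begin{lemma}\label{lem:H}
Let $v$ be a solution in $B_\rho$ with $v(0)=0$. Then $H_v(0^+)=0$ and $H_v$ is nondecreasing in $(0,\rho)$. Moreover:
\begin{enumerate}[label={\rm(\roman*)}]
\item If $v\in C^1(\overline{B_\rho})$ and $0<r<\rho$, then
\[
\EL(v;B_\rho)\geq\int_{B_\rho}(1-f)\dd x+H_v(r)\int_{B_\rho\setminus B_r}\frac{f^2}{|x|^2}\dd x .
\]
\item If $\rho=\infty$ and $\lim_{r\to\infty}H_v(r)=0$, then $v=OU$ for some orthogonal matrix $O$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A:=\nabla v(0)/f'(0)$. Since $v$ and $f$ are $C^1$ and vanish at the origin, as $r\to0$ we have $w\to A\theta$, $\nabla_\theta w\to\nabla_\theta(A\theta)$, and $rw_r\to0$, uniformly in $\theta$. Also $r^2/f\to0$. The components of $A\theta$ satisfy $-\Delta_\theta(A\theta)=(n-1)A\theta$, and hence $H_v(0^+)=0$.

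By Definition~\ref{def:sol} and \eqref{ode}, the map $w\in W^{2,2}_{\rm loc}(B_\rho\setminus\{0\})$ satisfies
\[
w_{rr}+\Big(\frac{n-1}{r}+\frac{2f'}{f}\Big)w_r+\frac{\Delta_\theta w+(n-1)w}{r^2}=\frac{w-\sigma}{f}.
\]
We multiply by $2r^2w_r$ and average over the sphere. As in Section~\ref{sec:field}, we have $2(w-\sigma)\cdot w_r=\partial_r(1-|w|)^2$ almost everywhere. Integrating by parts in $\theta$, we find that $H_v$ is locally absolutely continuous, with
\begin{equation}\label{Hprime}
H_v'(r)=\fint_{\Sph^{n-1}}\Big\{2r\Big(n-2+\frac{2rf'}{f}\Big)|w_r|^2+\Big(\frac{r^2}{f}\Big)'(1-|w|)^2\Big\}\dd\theta .
\end{equation}
By \eqref{fineq}, both coefficients in \eqref{Hprime} are positive. Thus $H_v$ is nondecreasing and nonnegative.

(i) By \eqref{CL}, \eqref{rep}, and \eqref{EU}, and since $f'>0$,
\[
\EL(v;B_\rho)\geq\int_{B_\rho}(1-f)\dd x+\int_{B_\rho}\Big\{f(1-|w|)^2+f^2\Big(|\nabla w|^2-\frac{n-1}{|x|^2}|w|^2\Big)\Big\}\dd x .
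\]
The mean of the last integrand over $\partial B_t$ equals
\[
\frac{f^2(t)}{t^2}\Big(H_v(t)+2t^2\fint_{\Sph^{n-1}}|w_r|^2\dd\theta\Big).
\]
This is nonnegative for every $t$, and it is at least $H_v(r)f^2(t)/t^2$ for $t\geq r$.

(ii) In this case $H_v\equiv0$, so \eqref{Hprime} gives $w_r\equiv0$ and $|w|\equiv1$. Hence $w=A\theta$ with $|A\theta|=1$ for all $\theta$. That is, $A$ is orthogonal and $v=AU$.
\end{proof}

We will apply Lemma~\ref{lem:H} to minimizers in large balls. For $R\geq2$, the direct method provides a minimizer $v_R$ of $\EL(\cdot\,;B_R)$ among $H^1$ maps equal to $u_*$ on $\partial B_R$.

Let us check that $v_R$ is a solution. Put $\sigma=v_R/|v_R|$ where $v_R\neq0$, and $\sigma=e_1$ elsewhere. We have $(1-|z|)^2\leq|z-\sigma(x)|^2$ for all $z\in\R^n$, with equality at $z=v_R(x)$. Therefore $v_R$ also minimizes $\int_{B_R}\{|\nabla v|^2+|v-\sigma|^2\}\dd x$, and so $-\Delta v_R+v_R=\sigma$. The maximum principle, applied to $v_R\cdot e$ for each unit vector $e$, gives $|v_R|\leq1$. By the boundary estimates for the Laplacian, $v_R\in W^{2,p}(B_R)$ for all $p<\infty$, and the norms $\|v_R\|_{C^{1,1/2}(\overline{B_R})}$ are bounded independently of $R$.

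The boundary datum has degree one, and thus $v_R$ vanishes somewhere. Let $a_R$ be a zero of smallest norm, and let $H_R$ be the function \eqref{H} associated with $v_R(a_R+\cdot)$.

\begin{proposition}\label{prop:zero}
As $R\to\infty$, we have $R-|a_R|\to\infty$ and $H_R(r)\to0$ for every $r>0$.
\end{proposition}

Since $u_*$ has infinite Dirichlet energy in the plane, we treat the cases $n\geq3$ and $n=2$ separately.

\begin{proof}[Proof for $n\geq3$]
\emph{Step 1: convergence at large scales.} Comparing with $u_*$, we have
\begin{equation}\label{upper}
\EL(v_R;B_R)\leq\int_{B_R}|\nabla u_*|^2\dd x=(n-1)\int_{B_R}\frac{\mathrm dx}{|x|^2}.
\end{equation}
Hence $\widetilde v_R:=v_R(R\,\cdot)$ satisfies
\[
\int_{B_1}e_R\dd x\leq\int_{B_1}|\nabla u_*|^2\dd x,\qquad\text{where }e_R:=|\nabla\widetilde v_R|^2+R^2(1-|\widetilde v_R|)^2 .
\]
Any weak $H^1$ limit of $\widetilde v_R$ takes values in $\Sph^{n-1}$, equals $u_*$ on $\partial B_1$, and has no more energy than $u_*$. By Proposition~\ref{prop:lin}, it is $u_*$. The last inequality then shows that $\widetilde v_R\to u_*$ strongly in $H^1(B_1)$ and that $e_R\to|\nabla u_*|^2$ in $L^1(B_1)$.

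\emph{Step 2: $|a_R|/R\to0$.} We use the homotopy by averages of Brezis and Nirenberg~\cite{BN}. Fix $\delta\in(0,1/2)$, and let $\tau\in(0,\delta/2)$ be chosen below. By Step 1 and \eqref{mono}, for all large $R$ we have
\[
t^{2-n}\EL(v_R;B_t(x))\leq C\tau^2/\delta^2\qquad\text{for }|x|=\delta R\text{ and }0<t\leq\tau R .
\]
Let $m_t(x):=\fint_{B_t(x)}v_R$ and $m_0:=v_R$. For $x$ and $t$ as above, the Poincar\'e and Cauchy-Schwarz inequalities give
\[
1-|m_t(x)|\leq\fint_{B_t(x)}|v_R-m_t(x)|+\fint_{B_t(x)}(1-|v_R|)\leq C\,\frac{\tau}{\delta}\Big(1+\frac1t\Big).
\]
Set $t_0:=1/(8C_0)$, and fix $\tau$ so small that the right-hand side is at most $1/2$ for $t\geq t_0$. For $t\leq t_0$ and $R$ large, \eqref{grad} yields $|m_t(x)-m_{t_0}(x)|\leq2C_0t_0=1/4$. Thus $\{m_t\}_{0\leq t\leq\tau R}$ is a homotopy of maps from $\partial B_{\delta R}$ to $\R^n\setminus\{0\}$.

As $R\to\infty$, $m_{\tau R}(Ry)$ converges to $\fint_{B_\tau(y)}u_*$ uniformly for $|y|=\delta$. The scalar product of this limit with $y$ is a positive constant. Hence, for $R$ large, $v_R$ has degree one on $\partial B_{\delta R}$ and vanishes in $B_{\delta R}$. Since $\delta$ is arbitrary, $|a_R|/R\to0$.

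\emph{Step 3: conclusion.} Let $\rho:=R-|a_R|$, so that $B_\rho(a_R)\subset B_R$ and $\rho/R\to1$. Write $I_R:=\int_{B_R}|x|^{-2}\dd x$ and fix $r>0$. By \eqref{asymp},
\[
\int_{B_\rho}(1-f)\dd x=(n-1+o(1))I_R\quad\text{and}\quad\int_{B_\rho\setminus B_r}\frac{f^2}{|x|^2}\dd x=(1+o(1))I_R .
\]
Lemma~\ref{lem:H}(i) and \eqref{upper} now give $0\leq H_R(r)\leq o(1)$.
\end{proof}

\begin{proof}[Proof for $n=2$]
As in~\cite{BBH}, we apply \eqref{poho} in the whole ball $B_R$. Using the boundary condition, we get
\begin{equation}\label{poho2}
2\int_{B_R}(1-|v_R|)^2\dd x+R\int_{\partial B_R}|\partial_\nu v_R|^2\dd\mathcal H^1=2\pi .
\end{equation}

\emph{Step 1: $R-|a_R|\to\infty$.} Otherwise, $R-|a_R|$ stays bounded along a sequence $R\to\infty$. Passing to a subsequence, $a_R/|a_R|\to p\in\Sph^1$, and the maps $v_R(Ra_R/|a_R|+\cdot)$ converge locally in $C^1$, up to the boundary, to a solution $v$ in the half-plane $\{x\cdot p<0\}$. This limit vanishes at some point. On the boundary line it satisfies $v=p$ and, by \eqref{poho2}, $\partial_\nu v=0$. Hence, extending $v$ and $\sigma$ by $p$, we obtain a solution in $\R^2$. It satisfies
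\[
|\Delta(v-p)|=|v-\sigma|\leq1-|v|\leq|v-p|\qquad\text{a.e. in }\R^2,
\]
and $v-p$ vanishes in a half-plane. By the unique continuation theorem for this differential inequality~\cite{Aron}, $v\equiv p$. This is a contradiction.

\emph{Step 2: conclusion.} Let $L\geq1$, and let $R$ be so large that $R-|a_R|\geq2L+1$. Write $v=v_R(a_R+\cdot)$ and $h=1-|v|\in[0,1]$. By \eqref{poho2}, there is $\rho\in[L,2L]$ such that $\fint h^2\leq L^{-2}$, where all averages are taken over $\partial B_\rho$. By \eqref{poho} and \eqref{poho2},
\[
\fint\big\{|v_\theta|^2-\rho^2|v_r|^2+\rho^2h^2\big\}=\frac1\pi\int_{B_\rho}h^2\dd x\leq1 .
\]
On the other hand, with $f$ and $f'$ evaluated at $\rho$, definition \eqref{H} reads
\[
f^2H_R(\rho)=\fint\Big\{|v_\theta|^2-|v|^2+\frac{\rho^2}{f}\big(h-(1-f)\big)^2-\rho^2\Big|v_r-\frac{f'}{f}v\Big|^2\Big\}.
\]
Combining the last two formulas and using $(h-(1-f))^2\leq h^2+(1-f)^2$, we obtain
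\[
f^2H_R(\rho)\leq\fint\Big\{1-|v|^2+\frac{\rho^2}{f}\big((1-f)h^2+(1-f)^2\big)+2\rho^2\frac{f'}{f}|v_r|\Big\}.
\]
By \eqref{asymp} and \eqref{grad}, the right-hand side is at most $C\fint h+C/\rho\leq C/L$. Since $f(\rho)\geq f(1)$ and $H_R$ is nondecreasing, we conclude that $0\leq H_R(r)\leq C/L$ for $r\leq L$. As $L$ is arbitrary, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Since $R-|a_R|\to\infty$, along a sequence $R\to\infty$ the maps $v_R(a_R+\cdot)$ converge in $C^1_{\rm loc}(\R^n)$ to a solution $v$ in $\R^n$ with $v(0)=0$. By Proposition~\ref{prop:zero} we have $H_v\equiv0$. Thus, by Lemma~\ref{lem:H}(ii), $v=OU$ with $O$ orthogonal.

Assume first that $\zeta$ has compact support. For $R$ large, the minimality of $v_R$ gives
\[
\int_{\operatorname{supp}\zeta}\big\{G\big(v_R(a_R+\cdot)+O\zeta\big)-G\big(v_R(a_R+\cdot)\big)\big\}\dd x\geq0 .
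\]
Passing to the limit, and using that $G(Oz)=G(z)$ for every map $z$, we get the result for $\zeta$. In the general case, we apply this to $\chi(\cdot/j)\zeta$, where $\chi$ is a cut-off function equal to $1$ near the origin, and let $j\to\infty$. Since $U$ and $\nabla U$ are bounded, the integrands are dominated by a multiple of $|\zeta|+|\nabla\zeta|$.
\end{proof}

\section{The calibration for the nonlocal energy}\label{sec:nonlocal}

We now return to $\R^d$, with $d\geq n$. The map $U(x')$ is a bounded solution of $-\Delta U+U=u_*$ in $\R^d$, and so it coincides with $k*u_*$. We keep denoting it by $U$.

Since $u_*$ is homogeneous of degree zero, the change of variables $x\mapsto\eps x$ turns $\E_{k_\eps}$ and $\C_\eps$ into $\eps^d\E_k$ and $\eps^d\C_1$, for the domain $\Omega/\eps$. It is therefore enough to study $\eps=1$. Given $u\in\A$, we write
\[
\varphi:=u-u_*,\qquad\eta:=k*\varphi,\qquad v:=k*u=U+\eta .
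\]
The map $\varphi$ is bounded and compactly supported. Hence $\eta\in C^1(\R^d)$, and $\eta$ and $\nabla\eta$ decay exponentially.

We first record an identity valid for every even kernel $J\in L^1(\R^d)$. Since $u$ and $u_*$ take values in the sphere, and $\varphi=0$ in $\Omega^c$,
\begin{equation}\label{diff}
\begin{split}
\E_J(u)-\E_J(u_*)&=\iint_{Q(\Omega)}\big\{u_*(x)\cdot u_*(y)-u(x)\cdot u(y)\big\}J(x-y)\dd x\dd y\\
&=-\int_{\R^d}\varphi\cdot\big(2J*u_*+J*\varphi\big)\dd x .
\end{split}
\end{equation}

\begin{lemma}\label{lem:equality}
For every $u\in\A$,
\[
\E_k(u)=\C_1(u)+2\int_{\R^d}\big(|v|-u\cdot v\big)\dd x .
\]
\end{lemma}

\begin{proof}
Testing the equations $(1-\Delta)U=u_*$ and $(1-\Delta)\eta=\varphi$ with $\eta$, we find
\begin{align*}
\C_1(u)-\E_k(u_*)&=\int_{\R^d}\big\{|\nabla\eta|^2+|\eta|^2+2\nabla U\cdot\nabla\eta+2U\cdot\eta-2(|v|-|U|)\big\}\dd x\\
&=\int_{\R^d}\big\{\varphi\cdot\eta+2u_*\cdot\eta-2(|v|-|U|)\big\}\dd x .
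\end{align*}
Since $|U|=u_*\cdot U$, we have
\[
|v|-|U|=(|v|-u\cdot v)+\varphi\cdot U+\varphi\cdot\eta+u_*\cdot\eta .
\]
Therefore
\[
\C_1(u)-\E_k(u_*)=-\int_{\R^d}\varphi\cdot(2U+\eta)\dd x-2\int_{\R^d}\big(|v|-u\cdot v\big)\dd x .
\]
By \eqref{diff}, the first term on the right is $\E_k(u)-\E_k(u_*)$.
\end{proof}

\begin{lemma}\label{lem:inequality}
For every $u\in\A$ we have $\E_k(u)\geq\C_1(u)\geq\E_k(u_*)$. Moreover, $\E_k(u)=\E_k(u_*)$ only if $u=u_*$ almost everywhere.
\end{lemma}

\begin{proof}
The first inequality follows from Lemma~\ref{lem:equality}, since $|u|=1$. For the second one, we apply Theorem~\ref{thm:local} to $\eta(\cdot,x'')$ for each $x''$ and integrate in $x''$. This gives
\begin{equation}\label{slice}
\C_1(u)-\E_k(u_*)\geq\int_{\R^d}|\nabla_{x''}\eta|^2\dd x\geq0,
\end{equation}
where the middle term is zero if $d=n$.

Assume now that $\E_k(u)=\E_k(u_*)$. If $d>n$, then \eqref{slice} shows that $\eta$ does not depend on $x''$. Since it decays at infinity, $\eta\equiv0$, and thus $\varphi=(1-\Delta)\eta=0$.

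If $d=n$, Lemma~\ref{lem:equality} gives $u\cdot v=|v|$ almost everywhere. Hence $v$ is a solution in $\R^n$ in the sense of Definition~\ref{def:sol}, with $\sigma=u$. We have $v\cdot x>0$ on large spheres, so $v$ vanishes at some point $a$. Let $w(x):=v(a+x)/f(|x|)$. By \eqref{asymp} and the decay of $\eta$, as $r\to\infty$ we have
\[
|w(r\theta)|=1+O(r^{-2})\qquad\text{and}\qquad r\nabla w(r\theta)\to\nabla u_*(\theta),
\]
uniformly in $\theta$. That is, $|\nabla_\theta w|^2\to n-1$ and $rw_r\to0$. It follows that $H_{v(a+\cdot)}(r)\to0$, and Lemma~\ref{lem:H}(ii) yields $v=OU(\cdot-a)$. Applying $1-\Delta$, we get $u=Ou_*(\cdot-a)$. Since $u=u_*$ outside a bounded set, letting $|x|\to\infty$ gives $O=I$, and then $a=0$.
\end{proof}

The main theorem follows by superposition.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After scaling, (a) is Lemma~\ref{lem:equality}. By \eqref{calib} and Lemma~\ref{lem:inequality},
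\[
\C_\eps(u_*)=\E_{k_\eps}(u_*)\leq\C_\eps(u)\leq\E_{k_\eps}(u)\qquad\text{for all }\eps>0\text{ and }u\in\A .
\]
All these quantities are nonnegative and measurable in $\eps$. By Tonelli's theorem, $\E_K=\int_0^\infty\E_{k_\eps}\dd\mu(\eps)$. Integrating with respect to $\mu$ we obtain \ref{C1}, \ref{C2}, and \ref{C3}, which proves (b).

If $u$ is not a.e. equal to $u_*$, then $\E_{k_\eps}(u)>\E_{k_\eps}(u_*)$ for every $\eps>0$, again by Lemma~\ref{lem:inequality}. Since $\mu\neq0$ and $\E_K(u_*)<\infty$, this gives (c).

It remains to check that $\E_s(u_*)<\infty$. Fix $\beta\in(2s,2)$. Then
\[
|u_*(x)-u_*(y)|^2\leq4\min\Big\{1,\frac{|x-y|^\beta}{|x'|^{\beta}}\Big\},
\]
and $|x'|^{-\beta}$ is locally integrable because $n\geq2$. The claim follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:GL}]
Let $\kappa$ be the kernel of $(1+(-\Delta)^s)^{-1}$. By Kato's formula~\cite{Kato}, for $\lambda\geq0$,
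\[
\frac1{1+\lambda^s}=\frac{\sin\pi s}{\pi}\int_0^\infty\frac{t^{s}}{1+2t^s\cos\pi s+t^{2s}}\,\frac{\mathrm dt}{t+\lambda}.
\]
Setting $t=\eps^{-2}$, we see that $\kappa$ is of the form \eqref{K}, with $\mu$ a probability measure. Thus $V=\kappa*u_*=F(|x|)u_*$, where $F(r)=\int_0^\infty f(r/\eps)\dd\mu(\eps)$ increases from $0$ to $1$.

The energy $\E_s$ of the translates of $u_*$ is uniformly bounded, by the last estimate in the previous proof. Hence, by Jensen's inequality, $\E_s(V)<\infty$ for every bounded domain. Moreover, $(-\Delta)^sV+V=u_*$ in the sense of distributions. By mollification, this equation can be tested with compactly supported maps in $H^s(\R^n)$.

Let $v=V+\eta$ be a competitor with finite energy. Then $\eta\in H^s(\R^n;\R^n)$ and $\eta=0$ in $\Omega^c$. Define $u=v/|v|$ where $v\neq0$, and $u=e_1$ elsewhere. We have $u\in\A$, and we set $\varphi=u-u_*$. Write $\|\eta\|^2:=\|(1+(-\Delta)^s)^{1/2}\eta\|_{L^2}^2$. Using the equation for $V$, together with $|v|=u\cdot v$ and $|V|=u_*\cdot V$, we obtain
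\begin{align*}
\mathcal F_s(v)-\mathcal F_s(V)&=\|\eta\|^2-2\int_{\R^n}\big(|v|-|V|-u_*\cdot\eta\big)\dd x\\
&=\|\eta\|^2-2\int_{\R^n}\varphi\cdot(V+\eta)\dd x .
\end{align*}
By Plancherel's theorem, $\|\eta\|^2-2\int\varphi\cdot\eta\dd x\geq-\int\varphi\cdot(\kappa*\varphi)\dd x$. Therefore, by \eqref{diff} and Theorem~\ref{thm:main},
\[
\mathcal F_s(v)-\mathcal F_s(V)\geq\E_\kappa(u)-\E_\kappa(u_*)\geq0 .
\]
If $\mathcal F_s(v)=\mathcal F_s(V)$, then $\varphi=0$ by Theorem~\ref{thm:main}(c). The previous identity then gives $\|\eta\|=0$.
\end{proof}

\appendix

\section{The profile of the leaves}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:f}]
Since $-\Delta U+U=u_*$, the map $U$ is $C^1$ in $\R^n$ and smooth away from the origin. It commutes with all orthogonal transformations. Hence $U(x)=f(|x|)\,x/|x|$ with $f(r)=U(re_1)\cdot e_1$ and $f(0)=0$, and the equation for $U$ becomes \eqref{ode}. We have $|U|<1$, because $k$ is a positive probability density and $u_*$ is not constant.

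Next, $u_*\in W^{1,1}_{\rm loc}(\R^n)$ and $\nabla u_*=(I-u_*\otimes u_*)/|x|$. For $\xi\neq0$, we have $\xi\cdot(\nabla u_*)\xi>0$ outside the line $\R\xi$. Thus $\nabla U=k*\nabla u_*$ is positive definite at every point. Its eigenvalues are $f'$ and $f/r$, and therefore $f'>0$ in $[0,\infty)$ and $f>0$ in $(0,\infty)$.

The function $\dv U=(n-1)\,k*|x|^{-1}$ is a convolution of two radially nonincreasing functions, so it is radially nonincreasing. Hence, for $|x|=r$,
\[
\frac{nf(r)}{r}=\fint_{B_r}\dv U\geq\dv U(x)=f'(r)+\frac{(n-1)f(r)}{r}.
\]
This gives $rf'\leq f$ and completes the proof of \eqref{fineq}.

Finally, let $h$ be smooth away from the origin and homogeneous of degree $-j$, with $j\in\{0,1\}$. The kernel $k$ is even, and $\int y_iy_l\,k(y)\dd y=2\delta_{il}$ since its Fourier symbol is $(1+|\xi|^2)^{-1}$. We expand $h(x-y)$ by Taylor's formula for $|y|\leq|x|/2$, and use the exponential decay of $k$ for $|y|>|x|/2$. This yields
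\[
k*h=h+\Delta h+O(|x|^{-j-3})\qquad\text{as }|x|\to\infty .
\]
Taking $h=u_*$, for which $\Delta u_*=-(n-1)u_*/|x|^2$, we get the first expansion in \eqref{asymp}. Taking $h=\nabla u_*$, we get the third one. The second follows from it, since $f'=u_*\cdot(\nabla U)u_*$ and $(\nabla u_*)u_*=0$.
\end{proof}

\end{document}
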